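# Perfect completeness from Unique Games: optimal inapproximability for a class of satisfiable CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a version of Raghavendra's theorem for *satisfiable* instances. For a broad class of constraint languages, the basic semidefinite program gives the optimal approximation on satisfiable instances, unless NP ⊆ BPP. The class contains graph $q$-coloring for every $q\ge3$. It also contains all Boolean languages whose relations are closed under complementation and connected under single-bit flips.

We obtain the sharp thresholds $0.8360\ldots$ for Max-3-Cut on 3-colorable graphs and $0.9122\ldots$ for satisfiable NAE-3SAT. We improve the hardness of satisfiable Max-$k$-CSP from $2^{\tilde O(k^{1/3})}/2^k$ to $4k^2/2^k$. We also show that almost all Boolean predicates are approximation resistant on satisfiable instances.

The reductions start from the Unique Games Theorem, despite its imperfect completeness. We scatter the errors of the unique game and then repair them locally.

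## 1. Introduction

Bhangale and Khot [BK] determined how well one can approximate satisfiable systems of linear equations over a non-abelian group. Behind their work is a general question: what is the approximation threshold of a constraint satisfaction problem (CSP) on satisfiable instances?

A *language* $\Gamma$ is a finite set of nonempty relations over a finite domain. An instance $I$ is a list of constraints, each applying a relation of $\Gamma$ to distinct variables. Let $\mathrm{opt}(I)$ be the largest fraction of constraints that can be satisfied. Let $\mathrm{sdp}(I)$ be the value of the basic semidefinite relaxation (Section 7). Put
$$s(\Gamma)=\lim_{c\uparrow1}\ \inf\{\mathrm{opt}(I):\mathrm{sdp}(I)\ge c\}.$$
The problem $\mathrm{Gap}_\Gamma(1,s)$ is to distinguish $\mathrm{opt}(I)=1$ from $\mathrm{opt}(I)\le s$.

In our theorems, **hard** means NP-hard under *randomized* polynomial-time many-one reductions with error $o(1)$.

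### Previous results

Raghavendra [Rag] showed that $s(\Gamma)$ is the threshold for *almost* satisfiable instances, assuming the Unique Games Conjecture. That conjecture is now a theorem [OAI1]. This does not settle the satisfiable case, because satisfiable unique games are easy, and for linear equations the two thresholds differ.

On satisfiable instances, tight results are known for particular families, such as 3SAT [Hås1] and equations over groups [BK, BZ]. Bhangale, Khot and Minzer [BKM] give algorithms and matching dictatorship tests for certain ternary predicates.

Braverman, Khot, Lifshitz and Minzer [BKLM] turn a class of dictatorship tests into hardness results with perfect completeness. They assume the Rich 2-to-1 Conjecture with perfect completeness, which to our knowledge remains open. The recent 4-to-1 and 2-to-1 theorems with perfect completeness [FMW, OAI2] do not assert richness.

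For satisfiable Boolean Max-$k$-CSP, the best unconditional soundness is Huang's $2^{\tilde O(k^{1/3})}/2^k$ [Hua]. Soundness $O(k^2)/2^k$ was known under the V Label Cover Conjecture [BG]. Soundness $(2k+1)/2^k$, for $k=2^m-1$, was known under the Rich 2-to-1 Conjecture [BKT, BKLM].

### New results

Two tuples are *adjacent* if they differ in exactly one coordinate. A relation is *connected* if its adjacency graph is connected. Write $\mathbf 1=(1,\dots,1)$.

**Definition.** A relation $R\subseteq\mathbb Z_q^k$ is *rotatable* if every $r\in R$ is joined to $r+\mathbf 1$ by a path in $R\cap\prod_j\{r_j,r_j+1\}$.

In particular, $R+\mathbf 1=R$. Every connected Boolean relation closed under complementation is rotatable. So is disequality on $\mathbb Z_q$ for $q\ge3$, since one of its two coordinates can always be incremented first.

**Theorem 1.** Let $\Gamma$ be a language of rotatable relations, and let $\varepsilon>0$. Then $\mathrm{Gap}_\Gamma(1,s(\Gamma)+\varepsilon)$ is hard.

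This is optimal: the algorithm of Raghavendra and Steurer [RS] achieves $s(\Gamma)-\varepsilon$. For these languages, satisfiable and almost satisfiable instances have the same threshold.

**Theorem 2.** Let $\varepsilon>0$.

(a) It is hard to distinguish 3-colorable graphs from graphs in which every 3-coloring properly colors at most an $\alpha_3+\varepsilon$ fraction of the edges. Here $\alpha_3=\frac7{12}+\frac3{4\pi^2}\arccos^2(-\frac14)$.

(b) For NAE-3SAT, even without negations, $\mathrm{Gap}(1,\frac3{2\pi}\arccos(-\frac13)+\varepsilon)$ is hard.

Part (a) uses Heilman's Plurality is Stablest theorem [Hei].

**Theorem 3.** For every prime $q$ and every $k\ge3$ with $q^2k^2<q^k$, there is a $k$-ary language over $\mathbb Z_q$ for which $\mathrm{Gap}(1,q^2k^2/q^k)$ is hard.

The table compares these results with the best unconditional bounds we know.

| Satisfiable instances of | Previous hardness | This paper | Algorithm |
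|---|---|---|---|
| Max-3-Cut | $16/17$ [AOTW] | $0.8360\ldots$ | $0.8360\ldots$ [GW] |
| NAE-3SAT without negations | $19/20$ [Gur] | $0.9122\ldots$ | $0.9122\ldots$ [Zwi] |
| Boolean Max-$k$-CSP | $2^{\tilde O(k^{1/3})}/2^k$ [Hua] | $4k^2/2^k$ | $\Omega(k/2^k)$ [CMM] |

The method also applies beyond rotatable relations.

**Theorem 4.** For a $1-o_k(1)$ fraction of all predicates $P\subseteq\{0,1\}^k$, with negated variables allowed, $\mathrm{Gap}_P(1,|P|/2^k+\varepsilon)$ is hard for every $\varepsilon>0$.

The version with imperfect completeness is due to Håstad [Hås2]; see also [AH].

**Theorem 5.** Let $R\subseteq D^k$ be connected, invariant under permutations of coordinates, and free of constant tuples. For every $c\ge|D|$, it is hard to distinguish satisfiable instances of $\mathrm{CSP}(R)$ from instances whose constraint hypergraph is not $c$-colorable.

This removes the Rich 2-to-1 assumption from a theorem of Banakh, Barsukov and Nakajima [BBN]. For example, it is hard to color a $(k-1)$-rainbow-colorable $k$-uniform hypergraph ($k\ge3$) with any constant number of colors. The same holds for $(k+1)$-strongly-colorable hypergraphs.

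### Outline and credits

The proof has three new ingredients.

1. We modify a unique game so that its violated edges have small *operator norm* (Section 3). After composition with a dictatorship test and random sparsification, the errors are sparse along every long path.
2. We attach *prices* to the symbols of the test. Any change to one variable can be accommodated by strictly cheaper changes to its neighbors. Scattered errors can then be repaired completely (Sections 4 and 5).
3. Prices could help a cheating assignment. We hide them at a random scale, so that they barely affect soundness (Section 6).

The composition with unique games follows [KKMO, Rag]. Sparsifying and deleting short cycles is classical; see [FV, Tre]. Prices are related to unfrozen variables in random CSPs [AR]. Averaging over many scales to retain perfect completeness appears in [Hås1, BKT], and in layered form in [BK].

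## 2. Priced tests

Let $\mathcal P(B)\subset\mathbb R^B$ be the simplex of distributions on a finite set $B$, with Euclidean norm $|\cdot|$. For $Q\subseteq B^k$, let $Q(u_1,\dots,u_k)$ be the probability that independent samples from $u_1,\dots,u_k\in\mathcal P(B)$ form a tuple in $Q$. Then
$$|Q(u_1,\dots,u_k)-Q(u'_1,\dots,u'_k)|\le\sqrt{|B|}\,\sum_j|u_j-u_j'|.\tag{1}$$

For a function $F$ on a product space $\Omega^n$, write $F=\sum_{X\subseteq[n]}F_X$ for its orthogonal (Efron–Stein) decomposition [O'D]. Put
$$\mathrm{Inf}^{\le d}_\ell(F)=\sum_{X\ni\ell,\ |X|\le d}\|F_X\|_2^2 .$$
Influences are convex in $F$. If $F$ is $\mathcal P(B)$-valued, each influence is at most $1$ and their sum is at most $d$.

Fix finite alphabets $D$ and $B$. A **test** has a finite set $V$ of *types*, each with a finite probability space $(\Omega_v,\nu_v)$ of full support. It also has a finitely supported distribution on *checks*. A check consists of:

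- relations $R\subseteq D^k$ and $Q\subseteq B^k$;
- types $v_1,\dots,v_k$;
- a distribution $\mu$ on $\prod_j\Omega_{v_j}$ with marginals $\nu_{v_j}$.

All probabilities are rational. Arities may vary, and in estimates $k\ge2$ is an upper bound on them. Except in Theorem 5, we will have $B=D$ and $Q=R$.

For a family $F$ of functions $F_v:\Omega_v^n\to\mathcal P(B)$, put
$$\mathrm{val}(F)=\mathbb E_{\text{check}}\ \mathbb E_{(\omega_1,\dots,\omega_k)\sim\mu^{\otimes n}}\ Q\big(F_{v_1}(\omega_1),\dots,F_{v_k}(\omega_k)\big).$$
Call $F$ *$(d,\tau)$-regular* if $\mathrm{Inf}_\ell^{\le d}(F_v)\le\tau$ for all $v,\ell$. The test has **soundness $s$** if for every $\varepsilon>0$ there are $d,\tau>0$ such that every $(d,\tau)$-regular family, for every $n$, has value at most $s+\varepsilon$.

A *price list* is a function $p:D\to\mathbb Z_{\ge0}$ with exactly one zero, called its *default*. A tuple $(p_1,\dots,p_k)$ of price lists is **valid for $R$** if:

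- its tuple of defaults lies in $R$; and
- whenever $p_j(b)>0$, there is a *witness* $r\in R$ with $r_j=b$ and $p_i(r_i)<p_j(b)$ for all $i\ne j$.

A test is **priced** if every symbol of every $\Omega_v$ carries a price list, and in every check each tuple in the support of $\mu$ is valid for $R$.

**Theorem 6 (transfer).** Suppose a priced test has soundness $s$, and let $\varepsilon>0$. Consider lists of constraints, each applying one of the test's pairs $(R,Q)$ to distinct variables. It is hard to distinguish these cases:

- some $D$-valued assignment satisfies all the relations $R$;
- every $B$-valued assignment satisfies at most an $s+\varepsilon$ fraction of the relations $Q$.

Sections 3–5 prove this theorem.

## 3. Unique games with scattered errors

A *game* has a finite vertex set and a probability distribution on *darts*, that is, directed edges. The distribution is invariant under reversal $e\mapsto\bar e$. Each dart carries a permutation $\pi_e$ of the label set, with $\pi_{\bar e}=\pi_e^{-1}$.

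Write $e^-$ and $e^+$ for the tail and head of $e$. Let $\varpi$ be the law of the tail, and let $P(e)$ be the probability of $e$ given its tail. Define
$$\mathrm{val}_2=\max_{f,f'}\ \Pr_e[f'(e^+)=\pi_e(f(e^-))],$$
where $f,f'$ range over labelings.

A labeling $f$ *violates* $e$ if $f(e^+)\ne\pi_e(f(e^-))$. Its *error operator* on $L^2(\varpi)$ is
$$(\mathsf E\psi)(y)=\mathbb E\big[1_{e\text{ violated}}\,\psi(e^+)\mid e^-=y\big].$$

**Unique Games Theorem** [OAI1, Theorem 1.1]. For all $\epsilon,\delta\in(0,\frac12)$ there is a polynomial-time reduction from 3SAT to unweighted bipartite unique games over a fixed alphabet. Satisfiable formulas give value at least $1-\epsilon$, and unsatisfiable formulas give value at most $\delta$.

Since these games are bipartite, value at most $\delta$ implies $\mathrm{val}_2\le\delta$.

**Lemma 7.** For every $\lambda>0$ there is a polynomial-time reduction from 3SAT to games over a fixed alphabet with the following properties. For satisfiable formulas, some labeling has $\|\mathsf E\|\le\lambda$. For unsatisfiable formulas, $\mathrm{val}_2\le\lambda$. All dart probabilities are rational and at least inverse polynomial.

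*Proof.* Let $N$ be large and put $L=N^2$. Apply the Unique Games Theorem with $\epsilon=L^{-2^L-1}$ and $\delta=N^{-2}$. We modify the game twice.

*The augmented game* has vertices $(u,\theta)$, where $\theta\in\{0,\dots,2^L-1\}$ is uniform. A step moves $u$ along a random dart and uses that dart's permutation. Independently, it chooses $b\in[L]$ uniformly and resamples the last $b$ binary digits of $\theta$. This game also has $\mathrm{val}_2\le\delta$ in the unsatisfiable case.

*The final game* has as vertices the $N$-tuples of augmented vertices. Its labels are pairs $(j,a)$, where $j\in[N]$ is a *slot* and $a$ is an original label. A step chooses $i\in[N]$ uniformly and resamples slot $i$ from the stationary distribution. Every other slot $j$ moves along an independent augmented dart $e_j$. The permutation fixes each $(i,a)$, and sends $(j,a)$ to $(j,\pi_{e_j}(a))$ for $j\neq i$. Both games are invariant under reversal.

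**Unsatisfiable case.** The label at the tail belongs to slot $i$ with probability $1/N$. For $j\ne i$, condition on the moves in all other slots. The probability that the two labels belong to slot $j$ and agree is then at most $\delta$. Hence $\mathrm{val}_2\le1/N+N\delta=2/N$.

**Satisfiable case.** Fix an original labeling that violates at most an $\epsilon$ fraction of the darts. Let $\mathrm{err}(u)$ be the fraction violated at $u$, and let $\mathsf P$ be the original random walk operator. Put
$$\phi=\sum_{t\ge0}2^{-t}\,\mathsf P^t(\mathrm{err}+\epsilon),\qquad \mathrm{lev}(u)=\lfloor\log_L(\phi(u)/\epsilon)\rfloor\ge0 .$$
Then $\phi\ge\mathrm{err}$, $\mathsf P\phi\le2\phi$ and $\mathbb E\phi\le4\epsilon$.

Let $z(u,\theta)=\theta-\mathrm{lev}(u)+\frac12$, and call $(u,\theta)$ *usable* if $z>0$. An unusable vertex has $\phi\ge L\epsilon$, so unusable vertices have measure at most $4/L$. A usable vertex has $\mathrm{err}\le\phi<\epsilon L^{2^L}=1/L$.

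Consider an augmented dart from $(u,\theta)$ to $(u',\theta')$, with values $z,z'$. Call it *charged* in any of the following cases. In each case we bound the probability conditional on an arbitrary tail.

1. The tail is usable and the dart is violated. This has probability at most $1/L$.
2. $\mathrm{lev}(u')\ge\mathrm{lev}(u)+2$. Then $\phi(u')>L\phi(u)$, which has probability at most $2/L$ by Markov's inequality.
3. The levels differ by at most one, $zz'<0$, and $|z'|\le|z|$. Put $\xi=|z|+\frac12\ge1$. Then $\xi-1\le|\theta-\theta'|\le2\xi$. For a given $b$, this requires $2^b\ge\xi$ and has probability at most $5\xi/2^b$. Averaging over $b$ gives at most $10/L$.

Suppose neither an augmented dart nor its reverse is charged. Then its endpoints are both usable or both unusable, and if they are usable the dart is satisfied.

At a final vertex, let $J$ be the first usable slot, or $1$ if there is none. Label the vertex by $J$ together with the original label of that slot. Call a final dart *charged* if some $e_j$ is charged, or slot $i$ is unusable at the head, or $i=J$ at the tail. Conditional on any tail, this has probability at most
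$$13N/L+4/L+1/N\le18/N.$$

If neither a final dart nor its reverse is charged, its endpoints have the same nonempty set of usable slots. They therefore have the same $J$. Moreover $J\ne i$ and $e_J$ is satisfied, so the final dart is satisfied.

Thus every violated dart is charged in at least one direction. By Cauchy–Schwarz,
$$\mathbb E\big[1_{e\text{ charged}}\,|\psi(e^-)\psi'(e^+)|\big]\le\sqrt{18/N}\,\|\psi\|_2\|\psi'\|_2 .$$
Applying this in both directions gives $\|\mathsf E\|\le2\sqrt{18/N}$. Take $N$ large enough. ∎

## 4. Repairing scattered errors

The *incidence graph* of an instance joins each constraint to its variables. A walk is *non-backtracking* if it never immediately reverses an edge.

**Lemma 8.** Consider a finite instance in which each variable has a price list and each constraint has a valid tuple of price lists. Let all prices be at most $W$, and put $K=4W+4$. Some edges of the incidence graph are marked *bad*. Assume:

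- on every other edge, the variable and its position in the constraint have the same price list;
- there is no infinite non-backtracking walk in which every $K$ consecutive edges include a bad edge.

Then the instance is satisfiable.

*Proof.* We direct the bad edges, and then push each error in the chosen direction until it disappears.

**Directing the bad edges.** An *arc* is a directed edge of the incidence graph. Say that $f$ *follows* $e$ if some non-backtracking walk of between $2$ and $K$ arcs starts with $e$ and ends with $f$. By the second assumption, this relation is acyclic on bad arcs. Let $\mathrm{rk}(e)$ be the length of the longest chain of bad arcs ending at $e$.

For each bad edge, choose one direction $e$ with $\mathrm{rk}(e)\ge\mathrm{rk}(\bar e)$, and call it a *source*. Then
$$\text{for sources } e,f, \text{ possibly equal, } \bar f \text{ does not follow } e.\tag{2}$$
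Otherwise $\bar e$ would also follow $f$, giving
$$\mathrm{rk}(\bar f)>\mathrm{rk}(e)\ge\mathrm{rk}(\bar e)>\mathrm{rk}(f)\ge\mathrm{rk}(\bar f).$$

A *stream* is a non-backtracking walk of at most $K/2$ arcs that starts with a source. An arc is *active* if it lies on a stream. Active arcs have three properties.

(a) *No edge is active in both directions.* Otherwise, join one stream to the reverse of the other along that edge. The resulting walk contradicts (2), unless it is a single arc. In that case both directions of one edge would be sources, which is also impossible.

(b) *Each node has at most one incoming active arc.* Otherwise, join one stream to the reverse of the other at that node. This contradicts (2).

(c) *There is no directed cycle of active arcs.* Such a cycle is non-backtracking by (a). By (b), a stream ending in an arc of the cycle runs entirely along the cycle. So every $K/2$ consecutive arcs of the cycle include a source, contradicting the second assumption.

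**The assignment.** Process the nodes in a topological order of the active arcs. We give each variable a value and each constraint a satisfying tuple.

- A node without an incoming active arc takes its default value or default tuple.
- A variable with an incoming active arc takes the value prescribed by the constraint at the tail of that arc.
- Suppose a constraint has an incoming active arc in position $j$, from a variable with value $b$. It takes its default tuple if $p_j(b)=0$, and otherwise a witness for $(j,b)$.

The two ends of every active edge agree. It remains to check an inactive edge. This edge is not bad, so it suffices to show that each of its endpoints takes its default.

This is immediate for an endpoint with no incoming active arc. Otherwise, take a shortest stream ending in the incoming arc. It has exactly $K/2=2W+2$ arcs, since a shorter stream could be extended along the inactive edge.

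By (a), every bad active arc is a source. By minimality, only the first arc of this stream is bad. So the value carried by each later arc has the same price at both ends of that arc. This price is unchanged on passing through a variable. On passing through a constraint, it strictly decreases or remains zero.

Between its second and last arcs, the stream passes through $W$ constraints. The last arc therefore carries price zero, and its head takes its default. ∎

## 5. Proof of the transfer theorem

Take $d,\tau$ from the soundness of the test with error $\varepsilon$. Let $W$ be the largest price and $K=4W+4$. Choose an integer $\Delta>k\ln|B|/\varepsilon^2$, and then choose
$$\lambda<\min\Big\{\frac{\varepsilon\tau^2}{4d|V|},\ \big(8(k\Delta)^3\big)^{-K}\Big\}.$$
It is essential that $\Delta$ and $K$ do not depend on $\lambda$. Apply Lemma 7, and identify the label set with $[n]$.

### The reduction

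A *cell* is a triple $x=(y,v,\omega)$, where $y$ is a game vertex, $v\in V$ and $\omega\in\Omega_v^n$. Define $\pi\omega$ by $(\pi\omega)_{\pi(\ell)}=\omega_\ell$. A random *query* is generated as follows.

1. Choose a center $y_0\sim\varpi$, a check, and $(\omega_1,\dots,\omega_k)\sim\mu^{\otimes n}$.
2. Choose independent random darts $e_1,\dots,e_k$ with tail $y_0$.
3. Output the pair $(R,Q)$ on the cells $x_j=(e_j^+,v_j,\pi_{e_j}\omega_j)$.

Let $w(x)$ be the expected number of occurrences of $x$ in a query. Let $\mathcal X$ be the set of cells with $w(x)>0$. Take the least integer $g\ge K$ such that $M=(k\Delta)^{2g}$ is at least $|\mathcal X|^4$, at least $1/\min_{\mathcal X}w$, and at least the input length. Then $M$ is polynomially bounded.

For each $x\in\mathcal X$, create $M_x=\lceil Mw(x)\rceil\le2Mw(x)$ variables, called its *copies*. Sample $\Delta M$ independent queries. In each position of each query, replace the cell by an independent uniformly random copy.

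Finally, delete every constraint on a cycle of length at most $2g$ in the incidence graph. A repeated variable counts as a cycle of length two.

### Counting paths and cycles

Fix a copy of $x=(y,v,\omega)$. Fix darts $e,e'$ with a common tail and with $e^+=y$. Count the triples (sampled constraint, $i$, $j$) with $i\ne j$ such that this copy is in position $i$, $e_i=e$ and $e_j=e'$. The expected count is at most
$$\frac{\Delta M}{M_x}\,w(x)P(\bar e)\cdot kP(e')\ \le\ k\Delta\,P(\bar e)P(e').\tag{3}$$
Here we used that $\nu_v^{\otimes n}$ is permutation invariant. Consequently, given $x_i=x$, the dart $\bar e_i$ is a random dart from $y$.

Distinct constraints are sampled independently, so the bounds (3) multiply along paths. Returning to a specified copy of $x$ costs an additional factor $1/M_x$. The expected number of cycles with $t$ constraints is therefore at most $|\mathcal X|(k\Delta)^t$.

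The expected number of deleted constraints is at most $g^2|\mathcal X|\sqrt M=o(M)$. So, with probability $1-o(1)$, only an $o(1)$ fraction is deleted.

### Unsatisfiable formulas

Fix a $B$-valued assignment to the copies. Let $f_{y,v}(\omega)\in\mathcal P(B)$ be the distribution of values among the copies of $(y,v,\omega)$. Define
$$F_{y_0,v}(\omega)=\mathbb E\big[f_{e^+,v}(\pi_e\omega)\mid e^-=y_0\big].$$
A sampled constraint is satisfied with probability $\mathbb E_{y_0}\mathrm{val}(F_{y_0})$.

Suppose this exceeds $s+2\varepsilon$. Then, for a set of $y_0$ of measure at least $\varepsilon$, there are $v,\ell$ with $\mathrm{Inf}^{\le d}_\ell(F_{y_0,v})>\tau$. In a first labeling, give $y_0$ this label $\ell$. By convexity, a random dart from $y_0$ satisfies $\mathrm{Inf}^{\le d}_{\pi_e(\ell)}(f_{e^+,v})\ge\tau/2$ with probability at least $\tau/2$.

At any vertex $y$, at most $2d|V|/\tau$ labels have influence at least $\tau/2$ in some $f_{y,v}$. Choose a second labeling at random from these lists. This gives $\mathrm{val}_2\ge\varepsilon\tau^2/(4d|V|)>\lambda$, a contradiction.

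So each assignment satisfies a sampled constraint with probability at most $s+2\varepsilon$. There are at most $|B|^{2kM}$ assignments. By Hoeffding's inequality, the probability that any of them satisfies more than an $s+3\varepsilon$ fraction is at most $|B|^{2kM}e^{-2\varepsilon^2\Delta M}=o(1)$. After deletion, the optimum is at most $s+3\varepsilon+o(1)$.

### Satisfiable formulas

Fix a labeling $f$ with $\|\mathsf E\|\le\lambda$. Give each copy of $(y,v,\omega)$ the price list of the symbol $\omega_{f(y)}$. Give a constraint with center $y_0$ the price lists of the symbols $(\omega_j)_{f(y_0)}$. This tuple is valid because the test is priced.

Mark the incidence in position $j$ bad if $f$ violates $e_j$. On all other incidences, the price lists agree.

A stationary walk in the game uses violated darts at $b$ specified steps with probability at most $\lambda^b$. Indeed, that probability is $\langle1,A1\rangle$, where $A$ is a product of $b$ copies of $\mathsf E$ and some contractions.

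There are at most $2kM\varpi(y)$ variables over the game vertex $y$. Consider paths with $2g$ edges that start at a variable and contain at least $g/K$ bad edges. By (3) and a union bound over the bad positions, their expected number is at most
$$2kM\,(k\Delta)^g\,4^g\lambda^{g/K}=2k\big(4(k\Delta)^3\lambda^{1/K}\big)^g\le2k\,2^{-g}=o(1).$$

Suppose there is no such path. After deletion, every non-backtracking walk of length $2g$ is a path. An infinite walk of the kind excluded in Lemma 8 would contain such a path, starting at a variable, with at least $\lfloor2g/K\rfloor\ge g/K$ bad edges. So Lemma 8 applies, and the instance is satisfiable.

Rescaling $\varepsilon$ proves Theorem 6. ∎

## 6. Adding prices without losing soundness

Let $D=\mathbb Z_q$. For $a\in\mathbb Z_q$ and $t\in[T]$, define a price list by
$$p_{a,t}(a)=0,\qquad p_{a,t}(a+i)=(i-1)T+t\quad(1\le i<q).\tag{4}$$
Say that $\sigma\in[T]^k$ *unlocks* $r\in R$ if $(p_{r_j,\sigma_j})_j$ is valid for $R$. This does not depend on the choice of $T\ge\max_j\sigma_j$. If $\sigma$ unlocks $r$, so does any vector of positive integers that preserves the strict inequalities among the $\sigma_j$.

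Call a test **scheduled** if every $\Omega_v$ is $\mathbb Z_q$, and each check admits a rational joint distribution of $(r,\sigma)\in R\times[k]^k$ such that:

- $r\sim\mu$, and $\sigma$ always unlocks $r$;
- for each $j$, the variable $\sigma_j$ is independent of $r_j$.

Note that $\sigma_j$ may depend on the other coordinates of $r$. Simply revealing it could therefore destroy soundness.

**Lemma 9.** Suppose a scheduled test has soundness $s$. For every $\varepsilon>0$ there is a priced test, with the same pairs $(R,Q)$, that has soundness $s+3\varepsilon$. Consequently, Theorem 6 also holds for scheduled tests.

*Proof.* Let $\kappa_1,\dots,\kappa_m$ be the laws of the variables $\sigma_j$, over all checks and positions. Choose integers $S,U$ with
$$k\sqrt{|B|}\,(4/S+4m/U)^{1/2}\le\varepsilon.$$
For $h\in[S]$, put $g_h=(2mk+2)^h$. A *step of kind $(h,i)$* is $g_h$ times a sample from $\kappa_i$.

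For a counter vector $c\in\mathbb Z_{\ge0}^{[S]\times[m]}$, let $\Lambda_c$ be the law of the following independent sum: a uniform element of $[kg_S]$, plus $c_{h,i}$ steps of each kind $(h,i)$. Its support is an interval of positive integers. Let $\Lambda_c^+$ be the law after adding an independent fair bit.

**The new test.** Its types are the pairs $(v,c)$ with all counters at most $U$. Type $(v,c)$ has measure $\nu_v\times\Lambda_c^+$. The symbol $(a,t)$ has the price list (4), with one sufficiently large $T$ for all types.

To choose a new check, choose independently:

- an old check;
- a uniform scale $h\in[S]$;
- a uniform $c\in\{0,\dots,U-1\}^{[S]\times[m]}$;
- for each position $j$, a uniformly random subset $A_j\subseteq[h-1]\times[m]$.

Let $\kappa_{i_j}$ be the law of $\sigma_j$. Position $j$ has type $(v_j,\ c+1_{A_j}+1_{(h,i_j)})$.

To sample the check's symbols, draw $(r,\sigma)$ and an independent $t\sim\Lambda_c$. Independently for each $j$, let $\zeta_j$ be a fair bit plus one step of each kind in $A_j$. Output
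$$(r_j,\ t+g_h\sigma_j+\zeta_j),\qquad j=1,\dots,k.$$
The marginals are correct because $\sigma_j$ is independent of $r_j$. Also
$$0\le\zeta_j\le1+mk(g_1+\dots+g_{h-1})<g_h.$$
So the strict inequalities among the $\sigma_j$ are preserved, and the new test is priced.

**Steps at a typical scale have little effect.** Let $F$ be a family for the new test. Extend it by constants to counters exceeding $U$.

Consider triples $(x,c,t)$, where $x\sim\nu_v^{\otimes n}$, $c$ is uniform as above, and $t\sim\Lambda_c^{\otimes n}$. A *move of kind $(h,i)$* increments $c_{h,i}$ and adds an independent step of that kind to each coordinate of $t$. It changes the law of the triple by $1/U$ in total variation, regardless of $n$.

Let $\mathsf A_{h,i}$ be the averaging operator that makes this move with probability $\frac12$. These operators commute.

For a $\mathcal P(B)$-valued function $H$ of the triple, let $H'$ be its value after the move, and put $\mathcal D_{h,i}(H)=\mathbb E|H-H'|^2$. Jensen's inequality and the parallelogram identity give
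$$\|\mathsf A_{h,i}H\|_2^2\le\mathbb E\Big|\frac{H+H'}2\Big|^2\le\|H\|_2^2+\frac1U-\frac14\mathcal D_{h,i}(H).\tag{5}$$

Define
$$G_v^1(x,c,t)=\mathbb E_{b\in\{0,1\}^n}F_{v,c}(x,t+b),\qquad G_v^{h+1}=\mathsf A_{h,1}\cdots\mathsf A_{h,m}G_v^h.$$
For any fixed $i$, we may apply $\mathsf A_{h,i}$ first. So (5) gives
$$\|G_v^{h+1}\|_2^2\le\|G_v^h\|_2^2+m/U-\tfrac14\mathcal D_{h,i}(G_v^h).$$
Summing over $h$ yields
$$\mathbb E_h\,\mathcal D_{h,i}(G_v^h)\le4/S+4m/U.\tag{6}$$

In the new test, average over the $A_j$ and $\zeta_j$, which are independent across positions. By multilinearity, the $j$th argument of $Q$ becomes
$$G^h_{v_j}(r_j,\ c+1_{(h,i_j)},\ t+g_h\sigma_j),$$
where $r_j,\sigma_j,t$ are now strings of length $n$. Since $\sigma_j$ is independent of $r_j$, this input is obtained from $(r_j,c,t)$ by a move of kind $(h,i_j)$. By (1), (6) and Cauchy–Schwarz,
$$\mathrm{val}_{\rm new}(F)\le\mathbb E_{h,c,t}\ \mathrm{val}_{\rm old}\big((G_v^h(\cdot,c,t))_v\big)+\varepsilon.\tag{7}$$

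**The restricted families are usually regular.** Take $d,\tau$ from the soundness of the old test with error $\varepsilon$. Assume that $F$ is $(d+d',\tau')$-regular, with $d',\tau'$ to be chosen. Fix $h,c,v$, and put $H(x,t)=G_v^h(x,c,t)$.

The function $H$ is an average of functions $\mathbb E_\zeta F_{v,c'}(x,t+\zeta)$. In each, the coordinates of $\zeta$ are independent and identically distributed, and include a fair bit.

In one coordinate, the operator $\psi\mapsto\mathbb E\psi(\cdot+\zeta)$ maps $L^2(\Lambda_{c'}^+)$ to $L^2(\Lambda_c)$. Its norm on mean-zero functions is less than $1$. Indeed, if it preserves the norm of $\psi$, then $\psi$ is constant on each set $t+\mathrm{supp}\,\zeta$. These sets overlap for consecutive $t$, and the support of $\Lambda_c$ is an interval, so $\psi$ is constant. Let $\rho<1$ bound these finitely many norms.

Decompose $H=\sum H_{X,Y}$ orthogonally, where $X$ indexes coordinates of $x$ and $Y$ indexes coordinates of $t$. The operators above respect this decomposition, and contract the $(X,Y)$ component by at least $\rho^{|Y|}$. Put
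$$H_\ell=\sum_{X\ni\ell,\ |X|\le d,\ |Y|\le d'}H_{X,Y},\qquad H_{\rm high}=\sum_{|Y|>d'}H_{X,Y}.$$
Then $\|H_\ell\|_2^2\le\tau'$, $\sum_\ell\|H_\ell\|_2^2\le d$ and $\|H_{\rm high}\|_2\le\rho^{d'}$. For each $t$,
$$\mathrm{Inf}^{\le d}_\ell(H(\cdot,t))\le2\,\mathbb E_x|H_\ell|^2+2\,\mathbb E_x|H_{\rm high}|^2 .$$

Hypercontractivity for finite product spaces [O'D, Chapter 10] gives $\|H_\ell\|_4^4\le C\|H_\ell\|_2^4$. Here $C$ depends only on $d+d'$ and the test. Hence
$$\mathbb E_t\max_\ell\mathrm{Inf}^{\le d}_\ell(H(\cdot,t))\le2\Big(\sum_\ell\|H_\ell\|_4^4\Big)^{1/2}+2\rho^{2d'}\le2\sqrt{Cd\tau'}+2\rho^{2d'}.$$
Choose $d'$, and then $\tau'$, to make this at most $\varepsilon\tau/|V|$. By Markov's inequality, the family in (7) is $(d,\tau)$-regular with probability at least $1-\varepsilon$. Thus $\mathrm{val}_{\rm new}(F)\le s+3\varepsilon$. ∎

Call a distribution on $\mathbb Z_q^k$ *shift invariant* if it is invariant under adding $\mathbf 1$.

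**Lemma 10.** Suppose that in every check $R$ is rotatable and $\mu$ is a shift-invariant distribution on $R$. Then the test is scheduled.

*Proof.* Choose a representative $r$ of each shift orbit in $R$, and a path from $r$ to $r+\mathbf 1$ as in the definition of rotatability. Let $\sigma_j$ be the rank of coordinate $j$ when coordinates are ordered by the time of their first change.

Consider the tuple just after coordinate $j$ first changes. Adding $(i-1)\mathbf 1$ to it gives a witness for the value $r_j+i$ under the prices (4). So $\sigma$ unlocks $r$. It also unlocks every shift of $r$, and we use it for the whole orbit.

Conditional on the orbit, each $r_j$ is uniform. Hence $r_j$ is independent of $\sigma$. ∎

## 7. Proof of Theorem 1

A solution of the *basic SDP* consists of vectors $b_{v,a}$ and a distribution $\mu_C$ on $\mathbb Z_q^k$ for each constraint $C=(R_C;v_1,\dots,v_k)$. The sum $\sum_ab_{v,a}$ must be the same unit vector $b_0$ for all $v$. For all $C,i,j,a,a'$, we require
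$$\langle b_{v_i,a},b_{v_j,a'}\rangle=\Pr_{r\sim\mu_C}[r_i=a,\ r_j=a'].$$
The value of the solution is $\mathbb E_C\,\mu_C(R_C)$.

If all relations are shift invariant, we may assume that every $\mu_C$ is too. To see this, average $\mu_C$ over shifts and replace $b_{v,a}$ by $q^{-1/2}\bigoplus_ib_{v,a+i}$.

Let $\mathsf T_\gamma$ be the operator that resamples each coordinate with probability $\gamma$. Write
$$\mathrm{acc}_{R,\mu}(F_1,\dots,F_k)=\mathbb E_{\mu^{\otimes n}}\,R(F_1(\omega_1),\dots,F_k(\omega_k)).$$
We use three analytic facts. In each, all one-coordinate marginals are uniform on $\mathbb Z_q$.

**Fact A** (Raghavendra [Rag]). Fix an SDP solution for $I$ and $\gamma,\varepsilon>0$. There are $d,\tau$ such that every $(d,\tau)$-regular family, indexed by the variables of $I$, satisfies
$$\mathbb E_C\,\mathrm{acc}_{R_C,\mu_C}(\mathsf T_\gamma F_{v_1},\dots,\mathsf T_\gamma F_{v_k})\le\mathrm{opt}(I)+\varepsilon.$$

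We recall the argument, since we use a separate function for each variable. Write $\mathsf T_\gamma F_v$ as a multilinear polynomial in the indicators $1_{\omega_\ell=a}$. Replace these by $1/q+\langle Z_\ell,b_{v,a}-b_0/q\rangle$, where the $Z_\ell$ are independent standard Gaussian vectors. Then project the output to the simplex.

First and second moments are preserved on every constraint. By the invariance principle for Lipschitz test functions [Mos, IM], acceptance changes by at most $\varepsilon$. For fixed Gaussians we have a product distribution on assignments to $I$, whose value is at most $\mathrm{opt}(I)$.

**Fact B** (smoothing, cf. [Mos]). Suppose $\mu$ has *gap* $\kappa>0$, meaning that
$$\mathbb E\,\mathrm{Var}(\psi(r_j)\mid r_{-j})\ge\kappa\,\mathrm{Var}\,\psi\quad\text{for all }j,\psi.$$
Then replacing every $F_j$ by $\mathsf T_\gamma F_j$ changes $\mathrm{acc}_{R,\mu}$ by at most
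$$k\sqrt q\,\sup_{i\ge0}\,(1-\kappa)^{i/2}\big(1-(1-\gamma)^i\big).$$
This tends to zero with $\gamma$.

*Proof.* Replace one function at a time. Conditional expectation given the other strings keeps the Efron–Stein components orthogonal. It contracts a component of degree $i$ by at least $(1-\kappa)^{i/2}$. Apply this to $F_j-\mathsf T_\gamma F_j$ and use Cauchy–Schwarz. ∎

**Fact C** (perturbation). If $\mu$ and $\mu'$ are at total variation distance $\theta$, then their acceptance probabilities on $(\mathsf T_\gamma F_j)_j$ differ by at most $2kq\,\theta^{1/4}\gamma^{-1/2}$.

*Proof.* Couple $r\sim\mu$ and $r'\sim\mu'$ optimally, independently in each coordinate. Put $\mathsf N\psi(a)=\mathbb E[\psi(r'_j)\mid r_j=a]$. This contraction preserves constants and mean-zero functions, and $\|\mathrm{Id}-\mathsf N\|\le2\sqrt{q\theta}$.

On components of degree $i$, it follows that $\|\mathrm{Id}-\mathsf N^{\otimes n}\|\le2i\sqrt{q\theta}$. For $G=\mathsf T_\gamma F_j$, the bound $i(1-\gamma)^{2i}\le1/\gamma$ gives
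$$\mathbb E|G(\omega_j)-G(\omega'_j)|^2=2\langle G,(\mathrm{Id}-\mathsf N^{\otimes n})G\rangle\le4\sqrt{q\theta}/\gamma .$$
Now apply (1). ∎

**Choosing scales.** For rotatable $R$, the uniform distribution $u_R$ has a positive gap. Indeed, for every $j$ and $a$, some shift of a rotation path contains adjacent tuples with $j$th coordinates $a$ and $a+1$. Zero conditional variance therefore forces $\psi$ to be constant.

Let $\kappa$ be the least such gap over $\Gamma$. Any $\mu\ge\eta u_R$ with uniform marginals has gap $\eta\kappa$, since expected conditional variance is a minimum of mean squared errors.

Fix $S$ with $k\sqrt{q/S}\le\varepsilon$, and put $\gamma_1=\frac12$. For $i=1,\dots,S$, make two choices in turn:

1. Choose a rational $\eta_i\in(0,1)$ so that the error in Fact C, with $\theta=3\eta_i$ and $\gamma=\gamma_i$, is at most $\varepsilon$.
2. Choose $0<\gamma_{i+1}<\gamma_i$ so that the error in Fact B, with gap $\eta_i\kappa$ and $\gamma=\gamma_{i+1}$, is at most $\varepsilon$.

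**The test.** Put $\eta=\min_i\eta_i$. By the definition of $s(\Gamma)$, there is an instance $I$ with $\mathrm{sdp}(I)\ge1-\eta$ and $\mathrm{opt}(I)\le s(\Gamma)+\varepsilon$. Take a shift-invariant optimal SDP solution.

Move the mass of each $\mu_C$ outside $R_C$ uniformly onto $R_C$, and approximate by rationals. This gives rational shift-invariant distributions $\mu'_C$ on $R_C$ whose average distance from $\mu_C$ is at most $2\eta$.

The types of the test are the variables of $I$. A check chooses $C$ and $i\in[S]$ uniformly, and uses the distribution
$$(1-\eta_i)\mu'_C+\eta_iu_{R_C}.$$
This test is scheduled by Lemma 10.

**Soundness.** Let $F$ be regular enough for Fact A to apply to each $\gamma_i$. For a check at scale $i$, make three replacements.

1. Replace $F$ by $\mathsf T_{\gamma_{i+1}}F$. This costs at most $\varepsilon$, by Fact B.
2. Replace $\mathsf T_{\gamma_{i+1}}F$ by $\mathsf T_{\gamma_i}F$. Each eigenvalue of $\mathsf T_{\gamma_i}$ is nondecreasing in $i$ and lies in $[0,1]$. So $\sum_i\|\mathsf T_{\gamma_{i+1}}F_v-\mathsf T_{\gamma_i}F_v\|_2^2\le1$ for every $v$. By (1), the average cost is at most $k\sqrt{q/S}\le\varepsilon$.
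3. Replace the check's distribution by $\mu_C$. By Fact C and concavity, the average cost is at most $\varepsilon$.

Fact A now gives $\mathrm{val}(F)\le\mathrm{opt}(I)+4\varepsilon\le s(\Gamma)+5\varepsilon$. Apply Lemma 9 and Theorem 6, and rescale $\varepsilon$. ∎

**The matching algorithm.** Given a satisfiable instance, Raghavendra and Steurer [RS] efficiently identify variables to obtain an instance on boundedly many variables, with SDP value arbitrarily close to $1$.

Its constraints may repeat variables, which our convention forbids. Replacing each variable by many copies removes the repetitions without lowering the SDP value. It follows that some choice of one distribution per variable has value at least $s(\Gamma)-\varepsilon$ when positions are sampled independently. We find these distributions by a grid search, and sample each original variable independently.

## 8. Applications

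### Proof of Theorem 2

In both cases, use one type and one check, with the uniform distribution on the relation. The test is scheduled by Lemma 10. By Lemma 9, it remains only to state its soundness.

(a) The uniform distribution on disequality over $\mathbb Z_3$ is the standard noise distribution with correlation $-\frac12$. Plurality is Stablest at this correlation [Hei, Theorem 1.3] states that functions $F:\mathbb Z_3^n\to\mathcal P(\mathbb Z_3)$ with vanishing influences have
$$\mathbb E\langle F(\omega_1),F(\omega_2)\rangle\ge1-\alpha_3-o(1).$$
By Fact B, low-degree influences suffice. So the test has soundness $\alpha_3$.

(b) Represent $F$ by $f:\{\pm1\}^n\to[-1,1]$. The test accepts with probability $\frac34(1-\mathrm{Stab}_{-1/3}(f))$. For functions with vanishing low-degree influences, Majority is Stablest [MOO, KKMO] gives
$$\mathrm{Stab}_{-1/3}(f)\ge1-\tfrac2\pi\arccos(-\tfrac13)-o(1).$$
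This is the required soundness. ∎

### Proof of Theorem 3

Choose $m$ with $k\le q^m<qk$, and distinct $u_1,\dots,u_k\in\mathbb F_q^m$. Put
$$H=\{(\langle a,u_j\rangle+b)_{j\le k}:a\in\mathbb F_q^m,\ b\in\mathbb F_q\}.$$
The uniform distribution on $H$ has uniform, pairwise independent coordinates, and $H+\mathbf 1=H$. Let
$$R=\{h+1^i0^{k-i}:h\in H,\ 0\le i<k\}.$$
Then $|R|<q^2k^2$. Starting at $h+1^i0^{k-i}$, increment coordinates $i+1,\dots,k$ and then $1,\dots,i$. This path stays in $R$. So $R$ and all its translates are rotatable.

Let $\Gamma$ consist of these translates. As in [AM], let $I$ impose every $R+b$, for $b\in\mathbb Z_q^k$, on the same $k$ variables. Every assignment has value $|R|/q^k$.

The uniform distributions on the sets $H+b$ all have the same pairwise marginals as the uniform distribution on $\mathbb Z_q^k$. They therefore form an SDP solution of value $1$. Hence $s(\Gamma)<q^2k^2/q^k$, and Theorem 1 applies. ∎

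### Proof of Theorem 4

Let $P$ be a uniformly random subset of $\{0,1\}^k$. The fixed vector $\sigma=(1,2,\dots,k)$ unlocks $r\in P$ exactly when $P$ meets each subcube
$$C_j(r)=\{r':r'_j\ne r_j,\ r'_i=r_i\text{ for all }i>j\}.$$

Put $m=\lceil\log_2 2k\rceil$. Partition the cube into *blocks* by fixing the coordinates after the $m$th. Each block has between $2k$ and $4k$ points. With probability $1-o(1)$, $P$ meets every block. In that event, $\sigma$ unlocks every point of
$$T=\{r\in P:\ P\cap C_j(r)\ne\emptyset\text{ for all }j\le m\}.$$
Each point belongs to $T$ with probability at least $\frac12\prod_{j\ge1}(1-2^{-2^{j-1}})>\frac18$. These events are increasing in $P$ and independent across blocks.

We show that, with probability $1-o(1)$, the set $T$ has two properties.

*It contains adjacent points in every direction.* By Harris's inequality, a given adjacent pair lies in $T$ with probability at least $1/64$. In each direction there are at least $2^k/(8k)$ pairs that use disjoint blocks. A union bound over directions proves the claim.

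*It is the support of a rational distribution $\mu$ with uniform, pairwise independent coordinates.* We follow the duality approach of [AH]. Let $\psi\ne0$ be a mean-zero polynomial of degree at most two on the cube.

Hypercontractivity gives $\|\psi\|_4\le3\|\psi\|_2$. Hence $\|\psi\|_1\ge\|\psi\|_2/9$ and $\Pr[\psi<0]\ge1/324$. The set $\{\psi<0\}$ therefore meets $\Omega(2^k/k)$ blocks, and misses $T$ with probability $\exp(-\Omega(2^k/k))$.

By Sauer's lemma there are only $2^{O(k^3)}$ such sets. So, with probability $1-o(1)$, every such $\psi$ is negative somewhere on $T$. By separation, the origin is then interior to the convex hull of the character vectors $(\chi_X(r))_{1\le|X|\le2}$, for $r\in T$. A strictly positive rational convex combination gives $\mu$.

Now let $I$ impose all translates $P+b$ on the same $k$ variables. The distributions $\mu+b$ form an SDP solution, and $\mathrm{opt}(I)=|P|/2^k$. Use these distributions as the checks of a test.

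They have a positive gap, by the first property. Facts A and B show that the test has soundness $|P|/2^k$. It is scheduled by the constant vector $\sigma$, so Lemma 9 and Theorem 6 apply. ∎

### Proof of Theorem 5

We may assume that every element of $D$ occurs in $R$. By symmetry, it then occurs in every coordinate. Let $\tilde R$ be the set of all tuples of price lists that are valid for $R$ and have prices at most $2|R|$. This relation is symmetric. We claim that it is nonempty and connected.

*Tuples with the same defaults are connected.* If $p,p'$ are valid and have the same defaults, their entrywise minimum is valid. Move from $p$ to that minimum by lowering one price at a time, in increasing order of the new prices.

Validity is preserved throughout. A processed entry has a witness whose positive prices have already been processed. An unprocessed entry keeps its old witness. The same procedure connects $p'$ to the minimum.

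*Adjacent defaults are connected.* Let $r,r'\in R$ differ only in coordinate $j$. Take a walk in $R$ of at most $2|R|$ steps that starts with $r,r'$ and visits every tuple. Let $p_i(b)$ be the first time at which coordinate $i$ equals $b$.

These prices are valid and have defaults $r$. Moreover, $p_j(r'_j)$ is the only price equal to $1$. Swapping $p_j(r_j)$ and $p_j(r'_j)$ gives an adjacent valid tuple with defaults $r'$. Since $R$ is connected, the claim follows.

Take the test with one type and the uniform distribution on $\tilde R$. It is priced by construction. Let $B=[c]$, and let $Q$ consist of the nonconstant tuples.

Because $\tilde R$ is connected, the maximal correlation across every bipartition of its coordinates is less than $1$. Under this condition, Mossel's theorem [Mos, Theorem 1.14 and Proposition 1.15] gives $\beta,d,\tau>0$ such that every $[0,1]$-valued, $(d,\tau)$-regular function $f$ with mean at least $1/c$ satisfies
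$$\mathbb E\prod_jf(\omega_j)\ge\beta .$$
Apply this to the most frequent color. The test has soundness $1-\beta$, and Theorem 6 with $\varepsilon<\beta$ completes the proof. ∎

## 9. What remains open

Our reductions are randomized, through the sampling in Section 5. We have not derandomized this step. A factor of order $k$ also remains between Theorem 3 and the Boolean algorithm of [CMM].

Theorem 1 does not cover all satisfiable CSPs, and some hypothesis is necessary. The relations $x_1+x_2+x_3+x_4=b$ over $\mathbb F_2$ are closed under complementation, yet their satisfiable instances are easy.

More generally, equations over groups, including those of [BK], admit no valid prices: no coordinate can change on its own. The same obstruction applies to projection constraints, so our method does not prove the Rich 2-to-1 Conjecture.

## References

- [AH] P. Austrin, J. Håstad. Randomly supported independence and resistance. *SIAM J. Comput.*, 2011.
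- [AM] P. Austrin, E. Mossel. Approximation resistant predicates from pairwise independence. *Comput. Complexity*, 2009.
- [AOTW] P. Austrin, R. O'Donnell, L.-Y. Tan, J. Wright. New NP-hardness results for 3-coloring and 2-to-1 label cover. *ACM Trans. Comput. Theory*, 2014.
- [AR] D. Achlioptas, F. Ricci-Tersenghi. Random formulas have frozen variables. *SIAM J. Comput.*, 2009.
- [BBN] D. Banakh, A. Barsukov, T.-V. Nakajima. Towards infinite PCSP: a dichotomy for monochromatic cliques. LICS 2026; arXiv:2605.09815.
- [BG] J. Brakensiek, V. Guruswami. The quest for strong inapproximability results with perfect completeness. *ACM Trans. Algorithms*, 2021.
- [BK] A. Bhangale, S. Khot. Optimal inapproximability of satisfiable $k$-LIN over non-abelian groups. STOC 2021.
- [BKLM] M. Braverman, S. Khot, N. Lifshitz, D. Minzer. An invariance principle for the multi-slice, with applications. arXiv:2110.10725.
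- [BKM] A. Bhangale, S. Khot, D. Minzer. On approximability of satisfiable $k$-CSPs, I–V. Surveyed in D. Minzer, The lens of Abelian embeddings, arXiv:2602.22183.
- [BKT] A. Bhangale, S. Khot, D. Thiruvenkatachari. An improved dictatorship test with perfect completeness. FSTTCS 2017.
- [BZ] A. Bhangale, Y. Zhang. Optimal inapproximability of generalized linear equations over a finite group. arXiv:2605.10010.
- [CMM] M. Charikar, K. Makarychev, Y. Makarychev. Near-optimal algorithms for maximum constraint satisfaction problems. *ACM Trans. Algorithms*, 2009.
- [FMW] Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
- [FV] T. Feder, M. Vardi. The computational structure of monotone monadic SNP and constraint satisfaction. *SIAM J. Comput.*, 1998.
- [Gur] V. Guruswami. Inapproximability results for set splitting and satisfiability problems with no mixed clauses. *Algorithmica*, 2004.
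- [GW] M. Goemans, D. Williamson. Approximation algorithms for MAX-3-CUT and other problems via complex semidefinite programming. *J. Comput. System Sci.*, 2004.
- [Hås1] J. Håstad. Some optimal inapproximability results. *J. ACM*, 2001.
- [Hås2] J. Håstad. On the approximation resistance of a random predicate. *Comput. Complexity*, 2009.
- [Hei] S. Heilman. Sharp hardness for MAX-3-CUT and Quantum MAX-CUT. arXiv:2608.00333.
- [Hua] S. Huang. Approximation resistance on satisfiable instances for sparse predicates. *Theory of Computing*, 2014.
- [IM] M. Isaksson, E. Mossel. Maximally stable Gaussian partitions with discrete applications. *Israel J. Math.*, 2012.
- [KKMO] S. Khot, G. Kindler, E. Mossel, R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.*, 2007.
- [MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.*, 2010.
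- [Mos] E. Mossel. Gaussian bounds for noise correlation of functions. *Geom. Funct. Anal.*, 2010.
- [OAI1] OpenAI. The Unique Games Theorem. Preprint, September 2026, github.com/openai/math.
- [OAI2] OpenAI. Perfect completeness for 2-to-1 games. Preprint, September 2026, github.com/openai/math.
- [O'D] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [Rag] P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
- [RS] P. Raghavendra, D. Steurer. How to round any CSP. FOCS 2009.
- [Tre] L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. STOC 2001.
- [Zwi] U. Zwick. Approximation algorithms for constraint satisfaction problems involving at most three variables per constraint. SODA 1998.
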